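\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\rmk}{\medskip\noindent{\bf Remark.\quad}}
\newcommand{\df}[1]{{\bf\emph{#1}}}
\newcommand{\rr}{\mathbb{R}}
\DeclareMathOperator{\smt}{smt}
\DeclareMathOperator{\mst}{mst}

\title{A sharp lower bound for the Steiner ratio of Euclidean spaces of all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Problems in network design, phylogenetics, and geometry often ask for the shortest network joining a finite set of points. Such a network may use additional junctions, and the Steiner ratio measures how much length these junctions can save. In 1976, Chung and Gilbert constructed networks on regular simplices whose ratio tends to $\sqrt3/(4-\sqrt2)=0.66983\ldots$. The conjecture named after them asserts that no set of points, in any dimension, has a smaller ratio. We prove this conjecture, and thereby determine the Steiner ratio of Hilbert space. The proof treats the junctions as virtual sources of a flux system and removes them by redirecting flux, a method from the theory of reaction networks.
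\end{abstract}

\section{Introduction}

Shortest connecting networks arise in the layout of cables and circuits, in the reconstruction of evolutionary trees, and as one-dimensional models of soap films~\cite{GP,HRW}. If the network may branch only at the given points, the optimum is a \emph{minimum spanning tree}, which is easy to compute. If it may branch anywhere, the optimum is a \emph{Steiner minimal tree}, which is hard to compute. The infimum of the quotient of the second length by the first, over all finite subsets of $\rr^d$, is the \emph{Steiner ratio} $\rho_d$.

Gilbert and Pollak~\cite{GP} conjectured that $\rho_d$ is attained by the regular simplex. This was disproved by Smith~\cite{Smith} for $3\le d\le 9$, and by Du and Smith~\cite{DS} for all $d\geq3$. Before that, Chung and Gilbert~\cite{CG} had constructed short trees on regular simplices, whose ratios converge to
\[
 \rho=\frac{\sqrt3}{4-\sqrt2}=0.66983\ldots
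\]
as the dimension grows. The \emph{Chung--Gilbert conjecture} states that $\rho_d\geq\rho$ for every $d$; see the survey~\cite{DLNP}. It is not affected by the counterexamples above.

The known lower bounds that hold in all dimensions are smaller. The bound $1/2$ is valid in every metric space~\cite{GP}. Graham and Hwang~\cite{GH} obtained $1/\sqrt3=0.577\ldots$, and Du~\cite{Du} obtained $0.615\ldots$, which is the best dimension-free bound that we know of. Even for the regular simplex, the optimal tree has only been conjectured~\cite{CG,Smith,FGKMP}.

The obstacle is that the junctions have unknown positions and can be joined in very many ways. Craciun, Jin, and Yu~\cite{CJY} met a similar obstacle in their study of complex-balanced reaction networks. They showed that a vertex whose outgoing flux vectors cancel, called a \emph{virtual source}, can be removed by redirecting the flux that passes through it. In this paper we apply that idea to Steiner trees, whose junctions are virtual sources when each edge carries a flux equal to the reciprocal of its length.

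For a finite set $X\subset\rr^d$, write $\smt(X)$ for the length of a Steiner minimal tree and $\mst(X)$ for the length of a minimum spanning tree (precise definitions are in Section~\ref{sec:networks}). We prove the following.

\begin{thm*}
For every $d\geq1$ and every finite set $X\subset\rr^d$,
\[
 \smt(X)\ \geq\ \frac{\sqrt3}{4-\sqrt2}\,\mst(X).
\]
The constant cannot be replaced by a larger one that is independent of $d$. More precisely, $\rho\le\rho_d\le\rho+0.8/d$.
\end{thm*}

Thus a minimum spanning tree is never more than $1.493$ times as long as the best possible network, whatever the dimension. We will see that the same holds in every space of nonnegative curvature. We also obtain the Steiner length of every regular simplex with unit edges up to an additive error of $0.8$.

Section~\ref{sec:networks} defines networks, and the configurations of points that come from metric trees. In Section~\ref{sec:flux} we use fluxes to obtain two operations on configurations: contracting all distances, and merging two points. Section~\ref{sec:main} contains the proof of the lower bound, which alternates these operations while keeping track of a \emph{weight}. In Section~\ref{sec:simplex} we recall the trees of Chung and Gilbert, which give the upper bound.

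\section{Networks and Steiner Trees}
\label{sec:networks}

We begin by fixing notation. General references on Steiner trees are~\cite{GP,HRW}.

\begin{defn}
A \df{configuration} is a finite family $X=(x_1,\dots,x_n)$ of points in a Euclidean space, with repetitions allowed. A \df{network} spanning $X$ is a finite connected graph with distinguished vertices $1,\dots,n$, together with a position $y_v$ for each vertex $v$, such that $y_i=x_i$ for $1\le i\le n$. The distinguished vertices are the \df{terminals}, and the others are the \df{Steiner points}. The \df{length} of the network is the sum of $|y_u-y_v|$ over its edges $uv$.
\end{defn}

\begin{defn}
The \df{Steiner length} $\smt(X)$ is the infimum of the lengths of the networks spanning $X$. The infimum over networks without Steiner points is $\mst(X)$. The \df{Steiner ratio} $\rho_d$ is the infimum of $\smt(X)/\mst(X)$ over all configurations of at least two distinct points in $\rr^d$.
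\end{defn}

\rmk Projecting a network onto the convex hull of $X$ does not lengthen it, so $\smt(X)$ does not depend on the ambient space. Without adding length, we can also pass to a spanning tree, delete Steiner points of degree one, bypass those of degree two, and split vertices using edges of length zero. For $n\geq3$ this produces a tree whose leaves are exactly the terminals and whose Steiner points have degree three. There are finitely many such trees, so $\smt(X)$ is attained by one of them. In such a tree, some two terminals are adjacent to the same Steiner point.

\begin{defn}
A configuration $X'=(x_1',\dots,x_n')$ is a \df{contraction} of $X=(x_1,\dots,x_n)$ if $|x_i'-x_j'|\le|x_i-x_j|$ for all $i,j$. The two configurations may lie in different spaces.
\end{defn}

Our induction runs over configurations whose \emph{squared} distances are the distances in a tree. These auxiliary trees are unrelated to the networks that span the configuration.

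\begin{defn}
A \df{rooted metric tree} $T$ is a finite tree with at least one edge, whose edges are intervals of positive length, together with a root $o$. Its path metric is $d_T$. A point $\zeta'\in T$ is \df{below} $\zeta$ if $\zeta$ lies on the segment $[o,\zeta']$. A \df{leaf} is a point with no other point below it, and a \df{branch point} is a point with at least two downward directions.

If the leaves are labelled $1,\dots,n$, the \df{configuration of} $T$ is $X_T=(x_1,\dots,x_n)$, where $x_i\in L^2(T)$ is the indicator function of $[o,i]$. These points span a finite-dimensional Euclidean space, and
\begin{equation}\label{eq:treedist}
 |x_i-x_j|^2=d_T(i,j).
\end{equation}
\end{defn}

\begin{ex}\label{ex:star}
Let $T$ be a star, rooted at its center, with edges of lengths $A_1,\dots,A_n$. Then $X_T$ consists of orthogonal vectors of norms $\sqrt{A_1},\dots,\sqrt{A_n}$. If all $A_i=1/2$, it is the vertex set $\Delta_n$ of a regular simplex with unit edges, and $\mst(\Delta_n)=n-1$.
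\end{ex}

\section{Fluxes on Networks}
\label{sec:flux}

Length depends on the Steiner points in a complicated way. Once a flux has been fixed on each edge, however, we can work with a quadratic quantity from which the Steiner points can be eliminated exactly. The fluxes below are the detailed-balanced fluxes of~\cite{CJY}.

\begin{defn}
A \df{flux} on a network assigns a number $J_{uv}=J_{vu}>0$ to each edge $uv$; we put $J_{uv}=0$ for all other pairs. Its \df{energy} is $\sum_{uv}J_{uv}|y_u-y_v|^2$, the sum being over the edges. A vertex $v$ is a \df{virtual source} if $\sum_uJ_{vu}(y_u-y_v)=0$.
\end{defn}

\begin{ex}
Take a Steiner minimal tree without edges of length zero, and let $J_{uv}=1/|y_u-y_v|$. Then the energy equals the length. The unit vectors along the edges at a Steiner point add up to zero, so every Steiner point is a virtual source.
\end{ex}

To remove a vertex $v$, put $\Lambda=\sum_uJ_{vu}$ and redirect the flux through $v$ by the rule
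\begin{equation}\label{eq:redirect}
 J'_{uu'}=J_{uu'}+\frac{J_{uv}J_{vu'}}{\Lambda}\qquad(u\neq u',\ \ u,u'\neq v).
\end{equation}
This is the rule of~\cite[Theorems 4.4 and 4.9]{CJY}, where the construction is traced to~\cite{LSH}. In circuit theory it is the star--mesh transformation, or Kron reduction~\cite{DB}. We need its classical effect on the energy.

\begin{lem}\label{lem:elim}
Fix a connected graph with terminals $1,\dots,n$, where $n\geq2$, and a flux $J$ on it. There are numbers $J^*_{ij}\geq0$ such that, for every configuration $X$ of $n$ points, the minimum of the energy over all positions of the Steiner points is
\[
 \sum_{i<j}J^*_{ij}\,|x_i-x_j|^2 .
\]
\end{lem}

\begin{proof}
Let $v$ be a Steiner point and let $\bar y=\Lambda^{-1}\sum_uJ_{vu}y_u$. Expanding the squares gives
\begin{equation}\label{eq:energy}
 \sum_uJ_{vu}|y_v-y_u|^2=\Lambda\,|y_v-\bar y|^2+\sum_{\{u,u'\}}\frac{J_{uv}J_{vu'}}{\Lambda}\,|y_u-y_{u'}|^2,
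\end{equation}
where the last sum is over unordered pairs of neighbors of $v$. So the energy is smallest when $y_v=\bar y$, that is, when $v$ is a virtual source. It then equals the energy of the flux~\eqref{eq:redirect} on the remaining vertices. The new graph is connected, and the new flux does not depend on any positions. Repeat until only the terminals remain.
\end{proof}

The coefficients $J^*_{ij}$ are nonnegative and do not depend on $X$. This gives our first operation.

\begin{prop}\label{prop:contract}
If $X'$ is a contraction of $X$, then $\smt(X')\le\smt(X)$.
\end{prop}

\begin{proof}
We may assume $n\geq2$. Take a network spanning $X$, with $N$ edges of lengths $\ell_e$ and total length $L$. For $\varepsilon>0$, the flux $J_e=1/(\ell_e+\varepsilon)$ has energy at most $L$. By Lemma~\ref{lem:elim}, the same graph can be positioned so that it spans $X'$ and has energy at most $L$. If $\ell'_e$ are the new edge lengths, the Cauchy--Schwarz inequality gives
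\[
 \sum_e\ell_e'\le\Big(\sum_e J_e^{-1}\Big)^{1/2}\Big(\sum_eJ_e\,(\ell_e')^2\Big)^{1/2}\le\sqrt{(L+N\varepsilon)L}.
\]
Let $\varepsilon\to0$ and take the infimum over networks.
\end{proof}

\rmk Proposition~\ref{prop:contract} is not new, as it also follows from Kirszbraun's extension theorem~\cite{Kir}.

\medskip
For the second operation we read the redirection backwards. By~\cite[Lemma 4.3]{CJY}, fluxes from a vertex $s$ to two vertices $x_1,x_2$ are equivalent to a single flux from $s$ to a virtual source $m$, which passes it on to $x_1$ and $x_2$. We introduce this virtual source and make it a terminal in place of $x_1$ and $x_2$. Reducing a Steiner tree at two terminals with a common neighbor is a classical device~\cite{Mel,GH}; the point here is the choice of $m$.

\begin{prop}\label{prop:merge}
Let $X$ consist of $n\geq2$ distinct points. After relabelling them, there are $\theta_1,\theta_2\geq0$ with $\theta_1+\theta_2=1$ such that the point $m=\theta_1x_1+\theta_2x_2$ satisfies
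\[
 \smt(X)\ \geq\ \smt(m,x_3,\dots,x_n)+\sqrt{1-\theta_1\theta_2}\;|x_1-x_2| .
\]
\end{prop}

\begin{proof}
The case $n=2$ is trivial. For $n\geq3$, take a shortest network in which the terminals $x_1,x_2$ are leaves adjacent to the same Steiner point, located at $s$. Put
\[
 R_i=|s-x_i|,\qquad R=R_1+R_2,\qquad \delta=|x_1-x_2|,\qquad\theta_1=R_2/R,\qquad\theta_2=R_1/R .
\]
Note that $R\geq\delta>0$. If $R_1R_2>0$, apply~\eqref{eq:energy} to these two edges alone, with fluxes $1/R_1$ and $1/R_2$. Then $\bar y=m$ and $\Lambda=1/(\theta_1\theta_2R)$, and~\eqref{eq:energy} reads $R=\Lambda|s-m|^2+\delta^2/R$. Hence
\[
 |s-m|^2=\theta_1\theta_2\,(R^2-\delta^2).
\]
This also holds if $R_1R_2=0$, because then $m=s$ and $\theta_1\theta_2=0$. By the Cauchy--Schwarz inequality,
\[
 |s-m|+\sqrt{1-\theta_1\theta_2}\;\delta=\sqrt{\theta_1\theta_2}\,\sqrt{R^2-\delta^2}+\sqrt{1-\theta_1\theta_2}\;\delta\le R .
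\]
Replacing the two edges by one edge from $s$ to $m$ therefore saves at least $\sqrt{1-\theta_1\theta_2}\,\delta$. The result is a network spanning $(m,x_3,\dots,x_n)$.
\end{proof}

\section{Bounding the Steiner length without Steiner points}
\label{sec:main}

The statements of Propositions~\ref{prop:contract} and~\ref{prop:merge} no longer mention Steiner points. What remains is to find a quantity that initially measures $\mst(X)$ and decreases slowly enough under merging. The length of a minimum spanning tree is not itself suitable. If we merge two vertices of a large regular simplex at their midpoint, it drops by $2-\sqrt3/2$, while Proposition~\ref{prop:merge} provides only $\sqrt3/2$. We use the following quantity instead.

\begin{defn}
The \df{height} $H(\zeta)$ of a point $\zeta$ of a rooted metric tree $T$ is the largest distance from $\zeta$ to a leaf below it. The \df{weight} of $T$ is
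\[
 W(T)=\int_T\frac{d\zeta}{2\sqrt{H(\zeta)}},
\]
where $d\zeta$ is the length measure.
\end{defn}

A segment of length $a$ that ends at a leaf and has no branch point in its interior contributes exactly $\sqrt a$. In particular $W(T)$ is finite, and the star of Example~\ref{ex:star} has weight $\sum_i\sqrt{A_i}$. The next lemma relates the weight to spanning trees through the single-linkage dendrogram~\cite{GR}.

\begin{lem}\label{lem:dendro}
Let $X$ be a metric space with $n\geq2$ points. There is a rooted metric tree $T$, whose leaves are labelled by the points of $X$, such that $d_T(i,j)\le\operatorname{dist}(x_i,x_j)^2$ for all $i,j$, and
\[
 W(T)-\sqrt{H(o)}=\mst(X)/\sqrt2 .
\]
\end{lem}

\begin{proof}
Fix a minimum spanning tree, and let $h$ be the length of its longest edge. For $0\le r\le h$, call two points $r$-equivalent if they are joined by a chain in $X$ with steps of length at most $r$. By Kruskal's algorithm, the number $N(r)$ of classes is one more than the number of edges of the spanning tree that are longer than $r$. Hence $\int_0^hN(r)\,dr=\mst(X)+h$.

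Let $T$ consist of the pairs $(S,r)$, where $0\le r\le h$ and $S$ is an $r$-equivalence class. Declare $(S,r)$ to be below $(S',r')$ if $S\subseteq S'$ and $r\le r'$, and use the length element $r\,dr$. The root is $(X,h)$, the leaves are the pairs $(\{x_i\},0)$, and $H(S,r)=r^2/2$.

If $r$ is the least value for which $x_i$ and $x_j$ are $r$-equivalent, then $d_T(i,j)=r^2\le\operatorname{dist}(x_i,x_j)^2$. Finally,
\[
 W(T)=\int_0^hN(r)\,\frac{r\,dr}{2\sqrt{r^2/2}}=\frac{\mst(X)+h}{\sqrt2},\qquad\sqrt{H(o)}=\frac h{\sqrt2}.\qedhere
\]
\end{proof}

From now on, let
\[
 C=\frac{1}{\sqrt2\,\rho}=\frac{2\sqrt2-1}{\sqrt3}.
\]
The simplest case of merging shows where this constant comes from. In a star, merging two leaves replaces edges of lengths $A_1,A_2$ by one edge of length $\theta_1^2A_1+\theta_2^2A_2$. Since $\sqrt{\alpha^2+\beta^2}\geq(\alpha+\beta)/\sqrt2$, the weight drops by at most the left side of the following inequality.

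\begin{lem}\label{lem:base}
If $A_1,A_2,\theta_1,\theta_2\geq0$ and $\theta_1+\theta_2=1$, then
\[
 \Big(1-\frac{\theta_1}{\sqrt2}\Big)\sqrt{A_1}+\Big(1-\frac{\theta_2}{\sqrt2}\Big)\sqrt{A_2}\ \le\ C\sqrt{1-\theta_1\theta_2}\,\sqrt{A_1+A_2}.
\]
\end{lem}

\begin{proof}
Since $1-\theta_1\theta_2\geq3/4$, we have
\begin{align*}
 \Big(1-\frac{\theta_1}{\sqrt2}\Big)^2+\Big(1-\frac{\theta_2}{\sqrt2}\Big)^2
 &=(1-\theta_1\theta_2)+\Big(\frac32-\sqrt2\Big)\\
 &\le(1-\theta_1\theta_2)\Big(1+\frac43\Big(\frac32-\sqrt2\Big)\Big)=C^2\,(1-\theta_1\theta_2).
\end{align*}
Now apply the Cauchy--Schwarz inequality.
\end{proof}

In a general tree, other branches may leave the path between the two merged leaves. The merged configuration then need not come from a tree. Our main technical result says that it can be contracted to one that does, with the same bound on the loss of weight as for a star. The construction is shown in Figure~\ref{fig:surgery}.

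\begin{figure}[h!]
\centering
\begin{tikzpicture}
 \node at (-0.5,1.1) {\bf (a)};
 \draw (0,0) node[left]{$1$}--(1,0);
 \draw (4.2,0)--(5.4,0) node[right]{$2$};
 \draw[very thick,blue] (1,0)--(4.2,0);
 \draw (3.4,0)--(3.4,0.9) node[above]{$o$};
 \foreach \x in {1,1.8,4.2} \draw[gray] (\x,0)--(\x,-1);
 \foreach \x in {0,1,2.6,3.4,4.2,5.4} \fill (\x,0) circle (1.5pt);
 \node[above] at (1,0) {$b_1$};
 \node[above] at (4.2,0) {$b_2$};
 \node[above] at (2.6,0) {$q$};
 \node[below] at (3.4,0) {$w$};
 \begin{scope}[xshift=8.5cm]
 \node at (-1,1.1) {\bf (b)};
 \draw[very thick,blue] (0,0)--(1.6,0);
 \draw (1.2,0)--(1.2,0.9) node[above]{$o$};
 \foreach \x in {0,0.4,1.6} \draw[gray] (\x,0)--(\x,-1);
 \draw[thick] (0.8,0)--(0.8,-0.55) node[below]{$*$};
 \foreach \x in {0,0.8,1.2,1.6} \fill (\x,0) circle (1.5pt);
 \node[left] at (0,0) {$b_1$};
 \node[right] at (1.6,0) {$b_2$};
 \node[above] at (0.8,0) {$q$};
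 \end{scope}
\end{tikzpicture}
\caption{(a) The tree $T$, with the spine drawn thick and the side branches in gray. (b) In $T'$, the leaves $1$ and $2$ are gone, the spine is shortened, and a new leaf $*$ is attached at $q$.}
\label{fig:surgery}
\end{figure}

\begin{thm}\label{thm:surgery}
Let $T$ be a rooted metric tree with $n\geq2$ leaves, and let $X_T=(x_1,\dots,x_n)$. Let $\theta_1,\theta_2\geq0$ with $\theta_1+\theta_2=1$, and put $m=\theta_1x_1+\theta_2x_2$. Then there is a rooted metric tree $T'$ with $n-1$ leaves and height function $H'$ such that
\begin{enumerate}
\item[(i)] $X_{T'}$ is a contraction of $(m,x_3,\dots,x_n)$;
\item[(ii)] $H'(o)\le H(o)$;
\item[(iii)] $W(T)-W(T')\le C\sqrt{1-\theta_1\theta_2}\;|x_1-x_2|$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $w$ be the lowest common ancestor of the leaves $1$ and $2$. For $i=1,2$, call the segment $[i,w]$ \emph{leg} $i$, and let $A_i$ be its length. Thus $|x_1-x_2|^2=A_1+A_2$. Let $b_i$ be the branch point on leg $i$ that is closest to the leaf $i$, possibly $w$ itself, and let $a_i=d_T(i,b_i)>0$. Call $[b_1,b_2]$ the \emph{spine}, and let $c\geq0$ be its length. Put
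\[
 \kappa=\theta_1^2+\theta_2^2,\qquad p=\theta_1^2a_1+\theta_2^2a_2>0 .
\]
Then $1/2\le\kappa\le1$. Since $\sqrt\kappa\geq\theta_i$ and $\sqrt\kappa\geq1/\sqrt2$, we also have
\begin{equation}\label{eq:kappa}
 \kappa\geq\theta_i/\sqrt2\qquad(i=1,2).
\end{equation}
Let $q$ be the point of the spine at distance $\theta_2^2c/\kappa$ from $b_1$, and hence at distance $\theta_1^2c/\kappa$ from $b_2$.

We obtain $T'$ from $T$ by three changes. Delete the half-open segments $[1,b_1)$ and $[2,b_2)$. Multiply all lengths along the spine by $\kappa$. Attach at $q$ a new edge of length $p$, ending at a new leaf $*$. The leaves of $T'$ are $*,3,\dots,n$, and we identify the points common to $T$ and $T'$. The construction is symmetric in the indices $1$ and $2$, so we may assume that $q$ lies on leg $1$.

\medskip
\emph{Proof of (i).} Distances between the leaves $3,\dots,n$ have not increased. If $\zeta$ is the point of the spine with $d_T(b_1,\zeta)=t$, then
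\begin{equation}\label{eq:newdist}
\begin{aligned}
 d_{T'}(*,\zeta)&=p+|\kappa t-\theta_2^2c|=p+|\theta_1^2t-\theta_2^2(c-t)|\\
 &\le p+\theta_1^2t+\theta_2^2(c-t)=\theta_1^2\,d_T(1,\zeta)+\theta_2^2\,d_T(2,\zeta).
\end{aligned}
\end{equation}
Now let $j\geq3$, and let $\zeta$ be the point of $[1,2]$ closest to $j$. It is a branch point, so it lies on the spine. By~\eqref{eq:treedist} and~\eqref{eq:newdist},
\begin{align*}
 |m-x_j|^2&=\theta_1d_T(1,j)+\theta_2d_T(2,j)-\theta_1\theta_2\,d_T(1,2)\\
 &=d_T(\zeta,j)+\theta_1^2\,d_T(1,\zeta)+\theta_2^2\,d_T(2,\zeta)\ \geq\ d_{T'}(*,j).
\end{align*}

\emph{Proof of (ii).} At a common point that does not have $*$ below it, clearly $H'\le H$. Taking $\zeta=w$ in~\eqref{eq:newdist} gives
\[
 d_{T'}(*,w)\le\theta_1^2A_1+\theta_2^2A_2\le\max(A_1,A_2)\le H(w).
\]
So $H'\le H$ on $[w,o]$ as well. This proves (ii). It also shows that $H'\le H$ at all common points outside the segment $[q,w]$.

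\medskip
\emph{Proof of (iii).} The common points off the spine contribute at least as much to $W(T')$ as to $W(T)$. Therefore
\begin{equation}\label{eq:loss}
 W(T)-W(T')\le\sqrt{a_1}+\sqrt{a_2}-\sqrt p+\int_{\text{spine}}\Big(\frac1{2\sqrt H}-\frac{\kappa}{2\sqrt{H'}}\Big)\,d\zeta,
\end{equation}
where $d\zeta$ is the length measure of $T$. Parametrize each leg by the distance $u$ in $T$ from its leaf, so that $H\geq u$. Let $u_0\in[a_1,A_1]$ be the parameter of $q$ on leg $1$.

On the part $a_1<u<u_0$ of leg $1$, and on the part $a_2<u<A_2$ of leg $2$, we have $H'\le H$. There the integrand in~\eqref{eq:loss} is at most $(1-\kappa)/(2\sqrt u)$.

On the part $u_0<u<A_1$ of leg $1$, the distance to $*$ in $T'$ is
\[
 M(u)=p+\kappa(u-u_0),
\]
and $H'\le\max(H,M(u))$. Since $\kappa\le1$, the function $z\mapsto z^{-1/2}-\kappa\max(z,M(u))^{-1/2}$ is nonincreasing. So on this part the integrand is at most
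\[
 \frac1{2\sqrt u}-\frac{\kappa}{2\sqrt{\max(u,M(u))}} .
\]
The function $M(u)-u$ is also nonincreasing. Hence there is $u_1\in[u_0,A_1]$ such that $M(u)\geq u$ for $u_0<u<u_1$, and $M(u)\le u$ for $u_1<u<A_1$. Note that
\[
 \sqrt p+\int_{u_0}^{u_1}\frac{\kappa\,du}{2\sqrt{M(u)}}=\sqrt{M(u_1)} .
\]
Inserting these bounds in~\eqref{eq:loss}, we obtain
\begin{equation}\label{eq:loss2}
 W(T)-W(T')\le\sqrt{A_1}+\sqrt{A_2}-\sqrt{M(u_1)}-\kappa B_1-\kappa B_2,
\end{equation}
where
\[
 B_1=(\sqrt{u_0}-\sqrt{a_1})+(\sqrt{A_1}-\sqrt{u_1})\geq0,\qquad B_2=\sqrt{A_2}-\sqrt{a_2}\geq0 .
\]

It remains to bound $M(u_1)$ from below. Since $\kappa\geq\theta_1^2$,
\[
 M(u_1)\geq\theta_1^2\,(a_1+u_1-u_0)+\theta_2^2\,a_2 .
\]
Since $a_1\le u_0\le u_1$, concavity of the square root gives
\[
 \sqrt{a_1+u_1-u_0}\ \geq\ \sqrt{a_1}+\sqrt{u_1}-\sqrt{u_0}=\sqrt{A_1}-B_1 .
\]
Using $\sqrt{\alpha^2+\beta^2}\geq(\alpha+\beta)/\sqrt2$, we find
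\[
 \sqrt{M(u_1)}\geq\frac{\theta_1}{\sqrt2}\big(\sqrt{A_1}-B_1\big)+\frac{\theta_2}{\sqrt2}\big(\sqrt{A_2}-B_2\big).
\]
Substitute this in~\eqref{eq:loss2}. By~\eqref{eq:kappa}, the coefficients of $B_1$ and $B_2$ are nonpositive, so
\[
 W(T)-W(T')\le\Big(1-\frac{\theta_1}{\sqrt2}\Big)\sqrt{A_1}+\Big(1-\frac{\theta_2}{\sqrt2}\Big)\sqrt{A_2}.
\]
Lemma~\ref{lem:base} now gives (iii).
\end{proof}

Theorem~\ref{thm:surgery} holds for every pair of leaves and all $\theta_1,\theta_2$. We can therefore apply it to whichever merge Proposition~\ref{prop:merge} supplies.

\begin{thm}\label{thm:tree}
Every rooted metric tree $T$ satisfies
\[
 C\,\smt(X_T)\ \geq\ W(T)-\sqrt{H(o)} .
\]
\end{thm}

\begin{proof}
We use induction on the number $n$ of leaves. If $n=1$, then $T$ is a segment and both sides vanish.

If $n\geq2$, the points of $X_T$ are distinct. Choose the labelling and $\theta_1,\theta_2$ by Proposition~\ref{prop:merge}, and let $T'$ be given by Theorem~\ref{thm:surgery}. By (i) and Proposition~\ref{prop:contract},
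\[
 C\,\smt(X_T)\geq C\,\smt(X_{T'})+C\sqrt{1-\theta_1\theta_2}\;|x_1-x_2| .
\]
By the induction hypothesis and (iii), the right side is at least
\[
 \Big(W(T')-\sqrt{H'(o)}\Big)+\Big(W(T)-W(T')\Big).
\]
By (ii), this is at least $W(T)-\sqrt{H(o)}$.
\end{proof}

The Chung--Gilbert conjecture follows.

\begin{thm}\label{thm:main}
Every finite subset $X$ of a Euclidean space satisfies $\smt(X)\geq\rho\,\mst(X)$.
\end{thm}

\begin{proof}
We may assume that $X$ has at least two points. Let $T$ be the tree of Lemma~\ref{lem:dendro}. By~\eqref{eq:treedist}, $X_T$ is a contraction of $X$. Proposition~\ref{prop:contract} and Theorem~\ref{thm:tree} give
\[
 \smt(X)\geq\smt(X_T)\geq\frac{W(T)-\sqrt{H(o)}}{C}=\frac{\mst(X)}{\sqrt2\,C}=\rho\,\mst(X).\qedhere
\]
\end{proof}

\subsection{Connection to nonnegative curvature}

The definitions of $\smt$ and $\mst$ make sense in any metric space. In the last proof, the space containing $X$ entered only through the inequality $\smt(X)\geq\smt(X_T)$.

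Call a geodesic metric space \emph{nonnegatively curved} if all its geodesic triangles are at least as thick as their Euclidean comparison triangles. Examples are Hilbert spaces, round spheres, and complete Riemannian manifolds of nonnegative sectional curvature. Lang and Schroeder~\cite{LS} proved that every $1$-Lipschitz map from a subset of such a space to a Euclidean space has a $1$-Lipschitz extension to the whole space.

\begin{thm}
Every finite subset $X$ of a nonnegatively curved geodesic space satisfies $\smt(X)\geq\rho\,\mst(X)$.
\end{thm}

\begin{proof}
Assume that $X$ has at least two points, and let $T$ be the tree of Lemma~\ref{lem:dendro}. The map $X\to X_T$ is $1$-Lipschitz. Its extension carries each network spanning $X$ to a network spanning $X_T$ that is no longer. Hence $\smt(X)\geq\smt(X_T)$, and we conclude as in Theorem~\ref{thm:main}.
\end{proof}

\section{Regular simplices}
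\label{sec:simplex}

Equality holds in Lemma~\ref{lem:base} when $A_1=A_2$ and $\theta_1=\theta_2=1/2$. This suggests merging the vertices of a regular simplex in equal pairs, then merging the midpoints in equal pairs, and so on. Reversing this process gives the balanced trees of Chung and Gilbert~\cite{CG}. We include their construction, in a form that covers every $n$.

\begin{prop}\label{prop:upper}
For every $n\geq2$ we have $\smt(\Delta_n)\le\rho\,n+0.13$.
\end{prop}

\begin{proof}
Write $\Delta_n=(e_1/\sqrt2,\dots,e_n/\sqrt2)$ in $\rr^n$. We first join $2^k$ of these points to the origin. Halve this set repeatedly, and call the resulting subsets of size $2^j$ the \emph{blocks of level} $j$. Put $\delta_j=2^{-(j-1)/2}$. The barycenter of a block of level $j$ has norm $\delta_j/2$. For $j\geq1$, the barycenters of its two halves are at distance $\delta_j$.

For $j=k,k-1,\dots,0$ we build a tree that contains the origin and lies in the span of the barycenters of level $j$. Each of these barycenters will be a leaf, at the end of its own edge of length at least $\delta_j/(2\sqrt3)$. For $j=k$, take the segment from the origin to the barycenter.

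Suppose the tree has been built for some $j\geq1$. Let $m$ be the barycenter of a block of level $j$, and let $m',m''$ be the barycenters of its halves. Let $s$ be the point on the edge ending at $m$ with $|s-m|=\delta_j/(2\sqrt3)$. The vector $m'-m''$ is orthogonal to all barycenters of level $j$, and hence to $s-m$. Therefore
\[
 |s-m'|=|s-m''|=\frac{\delta_j}{\sqrt3}\geq\frac{\delta_{j-1}}{2\sqrt3}.
\]
Replace the segment $[s,m]$ by $[s,m']$ and $[s,m'']$. This adds $\frac{\sqrt3}2\delta_j$ to the length. Doing so for every block of level $j$ gives the tree for $j-1$.

The final tree has length
\[
 \frac{\delta_k}2+\frac{\sqrt3}2\sum_{j=1}^k2^{k-j}\delta_j=\rho\,2^k+\big(2^{-1/2}-\rho\big)\,2^{-k/2}.
\]
For general $n$, split $\Delta_n$ according to the binary expansion of $n$, and join each part to the origin. The total length is at most
\[
 \rho\,n+\frac{2^{-1/2}-\rho}{1-2^{-1/2}}<\rho\,n+0.13 .\qedhere
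\]
\end{proof}

\begin{thm}
For all $n\geq2$ and $d\geq1$,
\[
 \rho\,(n-1)\le\smt(\Delta_n)\le\rho\,n+0.13
 \qquad\text{and}\qquad
 \rho\le\rho_d\le\rho+\frac{0.8}d .
\]
In particular $\rho_d\to\rho$, and the Steiner ratio of an infinite-dimensional real Hilbert space equals $\rho$.
\end{thm}

\begin{proof}
The lower bounds follow from Theorem~\ref{thm:main}, and the first upper bound is Proposition~\ref{prop:upper}. The simplex $\Delta_{d+1}$ embeds isometrically in $\rr^d$ and has $\mst(\Delta_{d+1})=d$. Thus $\rho_d\le\rho+(\rho+0.13)/d$, and $\rho+0.13<0.8$. Finally, a finite subset of a Hilbert space lies in a finite-dimensional subspace, and orthogonal projection onto that subspace does not lengthen networks.
\end{proof}

\section{Conclusion}

A Steiner tree can have its junctions anywhere, and can join them in very many ways. Regarding the junctions as virtual sources replaces these choices by two operations on the terminals alone, and the weight of a metric tree controls both. This proves that additional junctions never save more than the fraction $1-\sqrt3/(4-\sqrt2)$ of the length, and that large regular simplices are asymptotically extremal.

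Two questions are not settled here. We do not determine $\rho_d$ for any fixed $d\geq2$; in the plane, better lower bounds are known~\cite{CGr}. We also do not show that the trees of Chung and Gilbert are exactly optimal for the regular simplex, only that the balanced construction is optimal up to an additive constant.

\begin{thebibliography}{99}

\bibitem{CG} F.~R.~K. Chung and E.~N. Gilbert, \emph{Steiner trees for the regular simplex}, Bull. Inst. Math. Acad. Sinica, 4 (1976), pp.~313--325.

\bibitem{CGr} F.~R.~K. Chung and R.~L. Graham, \emph{A new bound for Euclidean Steiner minimal trees}, Ann. New York Acad. Sci., 440 (1985), pp.~328--346.

\bibitem{CJY} G.~Craciun, J.~Jin, and P.~Y. Yu, \emph{An efficient characterization of complex-balanced, detailed-balanced, and weakly reversible systems}, SIAM J. Appl. Math., 80 (2020), pp.~183--205.

\bibitem{DB} F.~D\"orfler and F.~Bullo, \emph{Kron reduction of graphs with applications to electrical networks}, IEEE Trans. Circuits Syst. I, 60 (2013), pp.~150--163.

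\bibitem{Du} D.-Z. Du, \emph{On Steiner ratio conjectures}, Ann. Oper. Res., 33 (1991), pp.~437--449.

\bibitem{DLNP} D.-Z. Du, B.~Lu, H.~Ngo, and P.~M. Pardalos, \emph{Steiner tree problems}, in Encyclopedia of Optimization, Kluwer, 2001.

\bibitem{DS} D.-Z. Du and W.~D. Smith, \emph{Disproofs of generalized Gilbert--Pollak conjecture on the Steiner ratio in three or more dimensions}, J. Combin. Theory Ser. A, 74 (1996), pp.~115--130.

\bibitem{FGKMP} H.~Fleischmann, G.~Gamboa Quintero, Karthik C.~S., J.~Mat\v{e}jka, and J.~Petr, \emph{On Steiner trees of the regular simplex}, arXiv:2312.01252, 2023.

\bibitem{GP} E.~N. Gilbert and H.~O. Pollak, \emph{Steiner minimal trees}, SIAM J. Appl. Math., 16 (1968), pp.~1--29.

\bibitem{GR} J.~C. Gower and G.~J.~S. Ross, \emph{Minimum spanning trees and single linkage cluster analysis}, Appl. Statist., 18 (1969), pp.~54--64.

\bibitem{GH} R.~L. Graham and F.~K. Hwang, \emph{Remarks on Steiner minimal trees}, Bull. Inst. Math. Acad. Sinica, 4 (1976), pp.~177--182.

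\bibitem{HRW} F.~K. Hwang, D.~S. Richards, and P.~Winter, \emph{The Steiner Tree Problem}, North-Holland, 1992.

\bibitem{Kir} M.~D. Kirszbraun, \emph{\"Uber die zusammenziehende und Lipschitzsche Transformationen}, Fund. Math., 22 (1934), pp.~77--108.

\bibitem{LS} U.~Lang and V.~Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal., 7 (1997), pp.~535--560.

\bibitem{LSH} G.~Lipt\'ak, G.~Szederk\'enyi, and K.~M. Hangos, \emph{Kinetic feedback design for polynomial systems}, J. Process Control, 41 (2016), pp.~56--66.

\bibitem{Mel} Z.~A. Melzak, \emph{On the problem of Steiner}, Canad. Math. Bull., 4 (1961), pp.~143--148.

\bibitem{Smith} W.~D. Smith, \emph{How to find Steiner minimal trees in Euclidean $d$-space}, Algorithmica, 7 (1992), pp.~137--177.

\end{thebibliography}
\end{document}
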